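# Flows with all orbits closed, or all but one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a closed connected manifold of dimension at least 5 has a smooth foliation by circles if and only if its Euler characteristic is zero. More precisely, for any $m\ge0$, every nowhere vanishing vector field on such a manifold is homotopic to a smooth one with exactly $m$ non-periodic orbits. We also construct smooth flows on closed 4-manifolds with exactly one non-periodic orbit. Hence a smooth foliation of a closed manifold can have a single non-compact leaf precisely when its codimension is at least 3.

## 0 Introduction

Which closed manifolds can be foliated by circles? The Euler characteristic has to vanish, but is anything else needed? Can one prescribe the homotopy class of the tangent field? And can all leaves but one be circles? The last question is a case of Hurder's Problem A.3.1 in [L], which asks how few non-compact leaves a foliation of a compact manifold can have.

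In low codimension compact leaves are rigid. Epstein [Ep] proved that a circle foliation of a compact 3-manifold is a Seifert fibration. Haefliger [Hae], in codimension 1, and Vogt [Vo3], in codimension 2, showed that a foliation of a compact manifold with one non-compact leaf has uncountably many. In any codimension there are similar results if some closed form is positive on the compact leaves [EMS], [Vo3]. Vogt left open what happens in codimension at least 3 without such a form.

On the other hand, Sullivan and Thurston [S] found circle foliations of closed 5-manifolds whose leaves have unbounded length, and Epstein and Vogt [EV] found one in dimension 4; see [C] for a recent variant. Vogt foliated Euclidean spaces by compact leaves [Vo1], [Vo2]. The closed examples live on special manifolds with much symmetry. We show that no symmetry is necessary.

By a *flow* we mean a nowhere vanishing $C^\infty$ vector field. Homotopies of flows are through flows.

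**Theorem 1.** *Let $M$ be a closed connected manifold of dimension $n\ge5$, and let $m\ge0$ be an integer. Every flow on $M$ is homotopic to a flow with exactly $m$ non-periodic orbits. In particular, $M$ has a $C^\infty$ foliation by circles if and only if $\chi(M)=0$.*

Thus every closed hyperbolic manifold of odd dimension at least 5 is foliated by circles, although it has no non-trivial circle action [Y]. Neither the simplicial volume nor the Pontryagin numbers are obstructions. The case $m=0$ is the opposite extreme to the theorems of Wilson [W] and Kuperberg [K], which remove all periodic orbits by a homotopy.

**Theorem 2.** *Let $m\ge0$, and let $N$ be a closed connected 4-manifold with $\chi(N)=2m+2$. Then the connected sum of $N$ with $m+1$ copies of $S^1\times S^3$ has a flow with exactly $m$ non-periodic orbits.*

For $m=1$ one may take $N=S^2\times S^2$. Multiplying the leaves by a torus, and using [Hae] and [Vo3] for the converse, we obtain the exact threshold in Hurder's problem.

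**Corollary.** *Let $p,q\ge1$. There is a $C^\infty$ foliation of a closed manifold, of dimension $p$ and codimension $q$, with exactly one non-compact leaf if and only if $q\ge3$.*

Both theorems come from an extension theorem. Call two flows *equivalent* if a diffeomorphism takes the oriented orbits of one to those of the other.

**Theorem 3.** *Let $W$ be a manifold without boundary of dimension $n\ge4$. Let $Z\subset W$ be a properly embedded submanifold of positive codimension with trivial normal bundle. Assume that each component of $Z$ is diffeomorphic to $S^3$, or to $S^1\times\mathbb R^k$ for some $k\ge1$. Let $X$ be a flow on $W$. If $n=4$, assume that $X$ is homotopic to the Hopf field along each $S^3$.*

*Let $F$ be any flow on $W\setminus Z$ homotopic to the restriction of $X$. Then there is a flow $F'$ on $W$, homotopic to $X$, such that $Z$ is a union of periodic orbits of $F'$ and the restriction of $F'$ to $W\setminus Z$ is equivalent to $F$.*

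There is no hypothesis on the dynamics of $F$ near $Z$. To prove Theorem 1 we start from a solid torus, add the rest of $M$ one handle at a time using the components $S^1\times\mathbb R^k$, and close up along 3-spheres.

The proof of Theorem 3 goes as follows. A neighbourhood of $Z$ has a free circle action. We first make $F$ transverse to an invariant hyperplane field. We then conjugate it to a flow which is invariant outside a family of disjoint flow boxes. If $Z$ is non-compact, the boxes can be pushed to infinity along $Z$, and a twist along the circles finishes the proof. If $Z=S^3$, the boxes must accumulate on $Z$. We then reproduce the holonomy of each box by a very small perturbation of the Hopf field. The orbits become very long in the process, and the Euler class of the Hopf fibration lets us cancel the resulting rotation exactly.

Several ingredients have precedents.

- Balancing rotation against an Euler class is the mechanism of [S], and cancelling rotations in a torus is that of [EV].
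- The use of large equivariant conjugacies goes back to Anosov and Katok [AK].
- Section 2 is a convex integration argument [G]. It is related to Hedicke's positive paths of diffeomorphisms [He].
- Lemma 4.1 uses the Muller–Tsuboi trick (see [T]).
- Decompositions into pieces $S^1\times\mathbb R^k$ are in the spirit of Asimov's round handles [As] and of [Vo1].

I do not know which closed 4-manifolds are foliated by circles, nor whether Theorems 1 and 2 hold for real analytic flows.

Section 1 fixes notation. Sections 2 and 3 carry out the first two steps and treat non-compact $Z$. Sections 4 and 5 treat the 3-sphere. Theorems 1 and 2 are proved in Section 6.

## 1 Tubes and homotopy classes

Let $W,Z,X,F$ be as in Theorem 3. All changes will be made in a locally finite family of disjoint tubular neighbourhoods of the components of $Z$. They can be made simultaneously, so we write as if $Z$ were connected. Its neighbourhood $T$ has one of two forms:

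(a) $T=S^1\times\mathbb R^k\times\mathbb R^c$, with coordinates $(\theta,y,w)$ and $R=\partial_\theta$;

(b) $T=S^3\times\mathbb R^c$, with $w\in\mathbb R^c$ and $R$ the Hopf field.

In both cases $Z=\{w=0\}$, and we arrange that the sets $\{|w|\le r\}$ are closed in $W$. On $T$ the flow $X$ is homotopic to $R$. This holds because $\pi_1(S^{n-1})=0$, because $\pi_3(S^{n-1})=0$ for $n\ge5$, and by hypothesis in the remaining case. So we assume $X=R$ on $\{|w|\le8\}$.

The field $R$ generates a free circle action, to which the words *invariant* and *equivariant* refer. Let $\pi:T\setminus Z\to Q$ be the quotient map. Then $Q$ is $\mathbb R^k\times(\mathbb R^c\setminus0)$ or $S^2\times(\mathbb R^c\setminus0)$, so it is diffeomorphic to an open subset of $\mathbb R^{n-1}$. Let $\alpha$ denote the form $dx_3+x_1dx_2$ on $Q$, and also its pull-back by $\pi$. Then

$$\alpha\wedge d\alpha\ \text{ vanishes nowhere},\qquad \alpha(R)=0,\qquad i_Rd\alpha=0. \tag{1}$$

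A *lift* of a flow $Y$ on $Q$ is an invariant flow projecting to $Y$. Two flows are *parallel* on a set if they are positive multiples of each other there.

**Definition 1.1.** A flow $G$ on $W\setminus Z$ is *oblique* if, for some $r>0$, it is nowhere tangent to $R$ on $\{0<|w|<r\}$. In this case $[G]$ denotes the homotopy class of the flow $(1-\lambda)G+\lambda R$ on $W$. Here $\lambda$ is a cut-off function supported in $\{|w|<r\}$ and equal to 1 near $Z$.

By convexity, $[G]$ does not depend on $\lambda$. It is constant along any path of flows which are oblique for a common $r$. If $G$ extends smoothly to $W$ by $R$ on $Z$, the extension represents $[G]$. We shall change $F$ by equivalences, keeping its class equal to the class $[X]$ of $X$, until it so extends.

## 2 Making a flow transverse to an invariant hyperplane field

Let $\alpha$ and $R$ satisfy (1) on some Riemannian manifold. Note that (1) is preserved by pull-back under diffeomorphisms. Let $\alpha_s$, $0\le s\le1$, be a path of 1-forms with $\alpha_0=\alpha$. We say that it is *attained in* an open set $U$ if for every $\epsilon>0$ there is an isotopy $\varphi_s$ of the identity, compactly supported in $U$ and moving points by less than $\epsilon$, such that

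$$|\varphi_s^*\alpha-\alpha_s|<\epsilon\quad\text{for all } s.$$

We use the same term for paths starting at other forms.

**Lemma 2.1.** *Let $t$ be a function on $U$ such that $\alpha\wedge dt$ vanishes nowhere, and let $f\in C_c^\infty(U)$. Then the path $\alpha+sf\,dt$ is attained in $U$.*

*Proof.* The conditions $R^jt=0$, $1\le j\le n+1$, have codimension $n+1$ in the space of jets. By Thom's transversality theorem we may therefore perturb $t$ so that $Rt$ does not vanish identically on any arc of an $R$-orbit.

Choose vector fields $C,E$ on $U$ with $\alpha(C)=dt(E)=1$ and $\alpha(E)=dt(C)=0$. All diffeomorphisms below preserve $t$. If $e(p,\tau)$ is a function or form on $U$ depending $2\pi$-periodically on a parameter $\tau$, we write $\langle e\rangle$ for its mean in $\tau$, and $e^N(p)=e(p,Nt(p))$.

*Step 1: adding an oscillating multiple of $dt$.* Let $\eta(p,\tau)$ be a 1-form with $\eta(C)>0$. Let $e(p,\tau)$ be a compactly supported function with $\langle e/\eta(C)\rangle=0$. Define the periodic function $h$ by $\partial_\tau h=e/\eta(C)$ and $h(p,0)=0$, and put

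$$\chi(p)=\exp\big(N^{-1}h^N(p)\,C\big)(p).$$

For large $N$ this map is $C^1$-close to the identity on each level set of $t$, so it is a diffeomorphism. Its derivative is bounded independently of $N$. Since $d(N^{-1}h^N)=(\partial_\tau h)^Ndt+O(1/N)$, we have

$$\chi^*\eta^N=\eta^N+e^Ndt+O(1/N).$$

This is uniform in an additional compact parameter, and $\chi$ is the identity if $e=0$.

*Step 2: the non-degenerate case.* Let $\beta$ be a 1-form with $\beta(C)>0$. Let $g\in C_c^\infty(U)$, and suppose that $\beta\wedge d\beta\wedge dt\ne0$ at all points of $\operatorname{supp}g$. We show that $\beta+sg\,dt$ is attained.

On $\operatorname{supp}g$ the restriction of $d\beta$ to $\ker\beta\cap\ker dt$ is non-zero. A partition of unity gives compactly supported sections $V_1,\dots,V_{2l}$ of this distribution with

$$2g=\sum_j d\beta(V_{2j-1},V_{2j}).$$

Put $a_{2j-1}=\cos j\tau$, $a_{2j}=j^{-1}\sin j\tau$, and

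$$b_s(p)=\exp(u_1V_1)\circ\dots\circ\exp(u_{2l}V_{2l})(p),\qquad u_i=sN^{-1/2}a_i(Nt(p)).$$

Since $\beta(V_i)=0$, the value of $\beta$ on the derivative of this expression with respect to $u_j$ is $\sum_{i<j}u_i\,d\beta(V_i,V_j)+O(1/N)$. Hence

$$b_s^*\beta=\beta+s^2e^Ndt+O(N^{-1/2}),\qquad e=\sum_{i<j}d\beta(V_i,V_j)\,a_ia_j'.$$

We have $\langle e\rangle=g$. Step 1 replaces $e^N$ by $g$, and it remains to reparametrize $s$.

*Step 3: the general case.* Let $A$ be the product of $R-(Rt)E$ with a compactly supported function equal to 1 near $\operatorname{supp}f$. Then $\alpha(A)=dt(A)=0$. Put $\gamma_u=\exp(uA)$ and $O=\{Rt\ne0\}$. On $O$ we have $\alpha\wedge d\alpha\wedge dt\neq0$, as one sees by contracting with $R$.

Fix a small $\delta>0$. For each $p\in\operatorname{supp}f$, some point $\gamma_u(p)$ with $|u|\le\delta$ lies in $O$. Otherwise these points would form an arc of an $R$-orbit on which $Rt=0$.

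Put $\eta(\cdot,\tau)=\gamma_{\delta\sin\tau}^*\alpha=\alpha+O(\delta)$. Choose a function $b(p,\tau)\ge0$, compactly supported in the open set where $\gamma_{\delta\sin\tau}(p)\in O$, such that $\langle b\rangle>0$ on $\operatorname{supp}f$. Then

$$g=fb\,\frac{\langle1/\eta(C)\rangle}{\langle b/\eta(C)\rangle}\qquad\text{satisfies}\qquad\Big\langle\frac{f-g}{\eta(C)}\Big\rangle=0.$$

By Step 1 we can fix $N$ and an isotopy $\chi_s$ such that $\chi_s^*(\eta^N+sg^Ndt)$ is as close as we wish to $\eta^N+sf\,dt$.

Now let $\omega(p)=\gamma_{\delta\sin Nt(p)}(p)$. Because $\alpha(A)=0$, we have exactly $\omega^*\alpha=\eta^N$. The support of $g^N$ lies in $\omega^{-1}(O)$, so Step 2 applies to $\beta=\eta^N$ and $g^N$. It gives an isotopy $\psi_s$ with $\psi_s^*\beta$ arbitrarily close to $\beta+sg^Ndt$. Thus $\omega\psi_s\chi_s$ pulls $\alpha$ back to a form close to $\alpha+sf\,dt$.

Finally, we join the identity to $\omega$ in a short initial interval of time by increasing the amplitude from 0 to $\delta$. During this interval the pulled back form stays within $O(\delta)$ of $\alpha$. ∎

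**Lemma 2.2.** *A path $\alpha_s$ of nowhere vanishing forms, with $\alpha_0=\alpha$ and constant outside a compact subset of $U$, is attained in $U$.*

*Proof.* Near any point $p$, and for $s$ near any $s_0$, there are coordinates $t_1,\dots,t_n$ such that each $dt_j$ is linearly independent of $\alpha_s$. Use a partition of unity and a fine subdivision of $[0,1]$. This approximates the path uniformly by a finite concatenation of paths $\eta+sf\,dt$, in each of which $\eta\wedge dt\ne0$ on $\operatorname{supp}f$.

Suppose that $\varphi^*\alpha$ is already close to the initial form $\eta$ of one of these paths. Then Lemma 2.1 applies to $\varphi^*\alpha$, $\varphi^*R$, $t$ and $f$. There are finitely many steps, and the errors add. ∎

We return to the setting of Section 1.

**Proposition 2.3.** *The flow $F$ is equivalent to a flow $F_1$ such that $\alpha(F_1)>0$ on $\{0<|w|\le4\}$ and $[F_1]=[X]$.*

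*Proof.* Add to $X$ a non-negative multiple of an invariant flow on which $\alpha$ is positive, supported in $\{|w|<8\}$. This gives a flow $X_0$ on $W\setminus Z$ with $\alpha(X_0)>0$ for $|w|\le7$, and with $[X_0]=[X]$. Let $X_s$ be a homotopy from $X_0$ to $F$. On $\{0<|w|\le7\}$ choose forms $\alpha_s$ with $\alpha_0=\alpha$ and $\alpha_s(X_s)>0$. Let $\kappa$ be a cut-off function equal to 1 for $|w|\le5$ and to 0 for $|w|\ge6$.

Choose $\lambda:W\setminus Z\to[0,1]$ such that each of $\operatorname{supp}\lambda$ and $\operatorname{supp}(1-\lambda)$ is a locally finite disjoint union of compact sets. A suitable periodic function of a proper function will do. Let $\sigma(s,p)$ move linearly from 0 to $\lambda(p)$ for $s\le\frac12$, and from $\lambda(p)$ to 1 for $s\ge\frac12$.

During each half, the path $\alpha_{\kappa\sigma}$ varies only on a locally finite disjoint union of compact sets. Apply Lemma 2.2 in disjoint neighbourhoods of these sets. In the second half we first add to the path the small error made in the first half.

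We obtain an isotopy $\varphi_s$ of $W\setminus Z$ such that $(\varphi_s^*\alpha)(X_\sigma)>0$ for $|w|\le5$, and such that $\varphi_s\{|w|\le5\}$ contains $\{0<|w|\le4\}$. The flows $(\varphi_s)_*X_\sigma$ are therefore positive on $\alpha$ in the latter set. They join $X_0$ to $F_1=(\varphi_1)_*F$. ∎

## 3 Flows which are invariant outside disjoint boxes

Let $Y$ be a flow on $Q$. A *box* is an embedded copy $P=D\times[0,1]\subset Q$, where $D$ is a closed $(n-2)$-disk, on which $Y$ is parallel to $\partial_z$. Here $z$ is the last coordinate.

**Definition 3.1.** Let $\{P_i\}$ be a family of disjoint boxes in $\{|w|<3\}$, locally finite in $Q$, and let $\hat Y$ be a lift of $Y$. A flow $G$ on $W\setminus Z$ is a *modification* of $\hat Y$ if the following hold for some $r>0$.

(i) Over each $P_i$ we have $dz(G)>0$, and $G$ is parallel to $\hat Y$ near the boundary.

(ii) On $\{0<|w|<r\}$, outside the sets $\pi^{-1}(P_i)$, the flow $G$ is parallel to $\hat Y$.

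We say that $(Y,\{P_i\})$ *presents* an oblique flow $F$ if *every* lift of $Y$ has a modification $G$ which is equivalent to $F$ and satisfies $[G]=[F]$.

This property is unchanged if $Y$ is multiplied by a positive function. It is also preserved if we transport all the data by an equivariant isotopy which is supported in $\{|w|\le3\}$ and changes $|w|$ by a bounded factor.

**Proposition 3.2.** *If $\alpha(F)>0$ on $\{0<|w|\le4\}$, then $F$ is presented by some $(Y,\{P_i\})$. We may assume that $|w|$ varies by less than one percent on each $P_i$.*

*Proof.* Choose $Y$ with $\alpha(Y)=1$, and a lift $Y_0$. Rescale $F$ so that $\alpha(F)=1$ for $|w|\le4$. Let $\lambda(w)$ be a cut-off function equal to 1 for $|w|\le2$ and to 0 for $|w|\ge3$. Put

$$\dot X=\lambda(Y_0-F),\qquad X_s=F+s\dot X.$$

*The boxes.* Choose an invariant metric on $\{0<|w|<4\}$ in which $Y_0$ is a unit vector orthogonal to $\ker\alpha$. Make $\ker\alpha$ so short that $|F-Y_0|\le1/100$. Give the base the quotient metric.

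Next, for a positive function $h$ on $Q$, multiply the metric by $h^{-2}$, the form $\alpha$ by $h^{-1}$, and the vector fields by $h$. Given $\delta>0$, we can take $h$ and $dh$ so small that the following holds, both upstairs and in $Q$. The ball of radius 100 about any point with $|w|\le3.5$ is relatively compact, $|w|$ varies by less than one percent on it, and it lies in a chart in which the metric, the form and the vector fields are $\delta$-close in $C^1$ to constant ones. The number $\delta$ will be small in terms of $n$ only.

Let $\{q_i\}$ be a maximal 1-separated subset of $\{|w|\le3.5\}\subset Q$. In the chart at $q_i$ take a flat disk $D_i$ of radius 10, parallel to $\ker\alpha(q_i)$. Its centre is to be displaced from $q_i$ by at most 1 in the direction of $\pm Y$.

The number of points $q_j$ within distance 30 of $q_i$ is bounded in terms of $n$. In the chart at $q_i$, the corresponding disks are horizontal up to $O(\delta)$. So we can choose the displacements one after another and make the disks pairwise disjoint. Thicken them along $Y$ to thin disjoint boxes $P_i$. On these $dz(X_s)>0$.

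Consider an orbit segment of $X_s$ of time length 10 which meets $\{|w|\le3\}$. Its midpoint projects to within 1 of some $q_i$. It therefore crosses $P_i$ from bottom to top, within distance 2 of the axis of the box. The same is true for $Y$. Hence there is a function $\mu\ge0$ on $Q$ whose integral along every such segment is at least 1. We take it supported within distance 3 of the axes, and in the middle thirds of the boxes with respect to $z$.

*The conjugacy.* We use Moser's method. Let $\beta:\mathbb R\to[0,1]$ be smooth, with $\beta(0)=1$ and $\beta=0$ on $[1,\infty)$. Write $\Phi_t=\exp(tX_s)$, and define

$$V_s(p)=\int_0^{10}\beta\Big(\int_0^t\mu(\Phi_{-u}p)\,du\Big)\,\big((\Phi_t)_*\dot X\big)(p)\,dt. \tag{2}$$

This vector field vanishes for $|w|\ge3.1$. Since $|D\Phi_t|\le2$ for $|t|\le10$, we have $|V_s|\le1/5$. Differentiate (2) along $X_s$ and integrate by parts. The boundary term at $t=10$ vanishes by the choice of $\mu$, and we get

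$$[X_s,V_s]=\dot X\qquad\text{wherever }\mu=0.$$

Subtract a multiple of $X_s$, supported inside the boxes, so that $dz(V_s)=0$ on the part of each box which is within distance 6 of the axis and in the middle half with respect to $z$. Then $|V_s|\le1/2$, and the last equation still holds modulo $X_s$.

Let $\varphi_s$ be the isotopy generated by $V_s$, and put $G_s=(\varphi_s)_*F$. We have

$$\frac{d}{ds}\varphi_s^*X_s=\varphi_s^*\big(\dot X-[X_s,V_s]\big).$$

So $G_s$ is parallel to $X_s$ along every trajectory of the isotopy which avoids $\operatorname{supp}\mu$.

A trajectory which meets $\operatorname{supp}\mu$ has length at most $1/2$. It therefore stays in one level of $z$, within distance 4 of the axis of one box. Near such a trajectory $\varphi_s$ preserves $z$, so $dz(G_s)>0$ along it.

Keep only the boxes meeting $\{|w|\le1\}$. We have shown that $G_1$ is a modification of $Y_0$. No $G_s$ is tangent to $R$ for $|w|\le1$, so $[G_1]=[F]$.

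*Other lifts.* Any lift has the form $\hat Y=Y_0+aR$, with $a$ a function on $Q$. Define a function $f$ on $Q$ by formula (2), using $Y$ in place of $X_s$ and the function $\lambda a$ in place of $\dot X$. Then $Yf=\lambda a$ wherever $\mu=0$. The equivariant diffeomorphism $\exp(fR)$ takes $Y_0$ to $Y_0+(Yf)R$. It therefore takes $G_1$ to a modification of $\hat Y$. The isotopy $\exp(sfR)$ shows that the class is unchanged. ∎

By Propositions 2.3 and 3.2 we may now assume that $F$ is presented by $(Y,\{P_i\})$ and that $[F]=[X]$. By isotopies supported in disjoint small neighbourhoods of the boxes, we can shrink each box into any neighbourhood of any of its interior points.

*Proof of Theorem 3 in case (a).* Shrink the boxes so that they miss $\{y=0\}$. Their union is closed in $Q$, so it misses $\{|y|\le\delta(w)\}$ for some positive continuous function $\delta$. Apply the diffeomorphism

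$$(\theta,y,w)\mapsto(\theta,\,y/l(w),\,w),$$

where $l>0$, $l(w)<|w|\delta(w)$ for $|w|\le1$, and $l=1$ for $|w|\ge2$. Afterwards the boxes miss a neighbourhood of $Z$.

Let $Y^h$ be a lift of $Y$. Choose $\epsilon:Q\to(0,\infty)$ so that $\epsilon Y^h$ extends smoothly by zero over $Z$. Then $F$ is equivalent to a modification of the lift $Y^h+R/\epsilon$, of class $[X]$. After rescaling, this modification equals $R+\epsilon Y^h$ near $Z$. So it extends by $R$. ∎

## 4 Realizing a diffeomorphism by a small perturbation

Let $D$ be a closed disk, and let $R=\partial_\theta$ on $S^1\times D$. Let $\psi$ be the end of an isotopy of the identity supported in $S^1\times\operatorname{int}D'$, where $D'\subset\operatorname{int}D$ is a closed disk.

Let $\mathcal G$ be the group of diffeomorphisms supported in $S^1\times D'$, with the $C^\infty$ topology. Let $\mathcal E\subset\mathcal G$ consist of the ends of equivariant isotopies of the identity in $\mathcal G$.

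**Lemma 4.1.** *Let $\mathcal U_1,\mathcal U_2,\dots$ be any neighbourhoods of the identity in $\mathcal G$. Then for some $m$ we can write*

$$\psi=e_mg_m\cdots e_1g_1e_0,\qquad e_i\in\mathcal E,\quad g_i\in\mathcal U_i.$$

*Proof.* Let $H$ be the set of elements of $\mathcal G$ which have such a factorization for every sequence $(\mathcal U_i)$. It contains $\mathcal E$. It is closed under products, since we may use a tail of the sequence for the second factor. It is also a closed subset of $\mathcal G$. Indeed, a point of its closure is $hg_1$ with $h\in H$ and $g_1\in\mathcal U_1$, and $h$ can be factored using $\mathcal U_2,\mathcal U_3,\dots$.

Let $\mathfrak h$ be the set of vector fields whose one-parameter groups lie in $H$. By the product formulas for sums and commutators, $\mathfrak h$ is a closed Lie algebra. It contains the invariant vector fields supported in $S^1\times D'$. It suffices to show that it contains all vector fields compactly supported in $S^1\times\operatorname{int}D'$, because $\psi$ is a limit of products of their exponentials.

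Let $V$ be a vector field compactly supported in $\operatorname{int}D'$, and let $f$ be a function of $\theta$. We claim that $fV\in\mathfrak h$. We may suppose that $V=g(x,y)\partial_x$ is compactly supported in an open coordinate cube, where $0<x<1$.

Choose an increasing diffeomorphism $u:(0,1)\to\mathbb R$ which equals $-\exp\exp(1/x)$ near 0 and $\exp\exp(1/(1-x))$ near 1. Both $1/u'$ and $u/u'$ vanish to infinite order at the endpoints. For a large constant $\Lambda$, the fields

$$V_0=(\Lambda/u')\,\partial_x,\qquad V_1=V_0+V$$

are positive multiples of $\partial_x$ on the cube. We have $V=hV_1-hV_0$ for a cut-off function $h(y)$.

Solve $V_jU_j=1$ with $U_j=0$ at $x=\frac12$. Let $\tilde h(y)$ be a cut-off function equal to 1 on $\operatorname{supp}h$. Near either endpoint $U_j-u/\Lambda$ depends only on $y$. Hence $A_j=\tilde hU_jV_j$, extended by zero, is smooth. Moreover

$$\exp(sA_j)_*(fhV_j)=e^sfhV_j.$$

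So $fhV_j$ is conjugate under $\mathcal E$ to arbitrarily small multiples of itself, and it lies in $\mathfrak h$. This proves the claim.

For a function $g$ compactly supported in $\operatorname{int}D'$ we have $[fV,gR]=f\,(Vg)R-f'gV$. Thus $f\,(Vg)R\in\mathfrak h$. Every compactly supported function on $\operatorname{int}D'$ has the form $Vg$. Expanding in Fourier series in $\theta$ completes the proof. ∎

For a flow on $K\times[a,b]$ which has positive $z$-component and is tangent to $\partial K\times[a,b]$, the *transit map* $K\to K$ is obtained by following the orbits from bottom to top.

**Lemma 4.2.** *For each $k$ there is a constant $c_k$ with the following property. Given $\psi$ as above and $v>0$, there exist*

- *a function $\sigma:[0,1]\to(0,1]$, equal to 1 near the endpoints, with $|\sigma|_{C^k}\le c_k$, and*
- *a vector field $\Xi$, compactly supported in the interior of $S^1\times D\times[0,1]$, with $dz(\Xi)=0$ and $|\Xi|_{C^k}\le v$,*

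*such that the transit map of $R+v\sigma(z)\partial_z+\Xi$ is the transit map of $R+v\sigma(z)\partial_z$ followed by $\psi$.*

*Proof.* Suppose $\sigma$ is given, and let $\tau(z)=\int_z^1dz'/(v\sigma(z'))$. Let $\xi_z$ be a time-dependent vector field on $S^1\times D$ generating an isotopy from the identity to $\psi$. Then

$$\Xi=v\sigma(z)\,\exp(-\tau(z)R)_*\xi_z$$

gives the required transit map. We have to choose $\sigma$ and $\xi$ so that $\Xi$ is small.

Take disjoint closed intervals $J_1<J_2<\cdots$ in $(\frac14,\frac34)$. Take bump functions $\zeta_i$ equal to 1 on $J_i$, with disjoint supports in $(\frac14,\frac34)$. Choose numbers $u_i>0$ with $\sum|u_i\zeta_i|_{C^k}\le\frac12$.

Suppose that $\sigma=u_i$ on $J_i$. Then $\tau$ is affine there, with known slope. So there is a neighbourhood $\mathcal U_i$ of the identity such that any $g\in\mathcal U_i$ can be generated during $J_i$ with $|\Xi|_{C^k}\le v$. This $\mathcal U_i$ does not depend on the values of $\sigma$ elsewhere, which only change $\tau|_{J_i}$ by a constant.

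Factor $\psi$ by Lemma 4.1. On $[\frac14,\frac34]$ put

$$\sigma=u_0+\sum_{i=1}^m(u_i-u_0)\zeta_i,$$

and interpolate between $u_0$ and 1 outside this interval by a fixed cut-off function. Generate $g_i$ during $J_i$. Generate $e_0,\dots,e_m$ by invariant vector fields in the gaps between the supports of the $\zeta_i$, where $\sigma=u_0$. In these gaps $\Xi=vu_0\xi_z$. Both estimates now hold if $u_0>0$ is small enough. ∎

## 5 Extension over the 3-sphere

The slowing down in Lemma 4.2 creates a large rotation. We shall cancel it using two further zones, in one of which the direction of rotation is in effect reversed. This is where the Euler class enters.

We are in case (b). Choose interior points of the boxes $P_i$ with distinct $w$-coordinates. These coordinates form a discrete closed subset of $\mathbb R^c\setminus0$. Surround them by disjoint closed balls $B_i$, on each of which $|w|$ varies by less than one percent. Shrink $P_i$ into the interior of the slab $S_i=S^2\times B_i$. The balls $B_i$ converge to 0.

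We describe a construction in one slab $S=S_i$, and omit the index.

Enlarge $P$ to a box $D^+\times[0,9]\subset\operatorname{int}S$ in which $P=D\times[7,8]$ and $D\subset\operatorname{int}D^+$. Rescale $Y$ so that $Y=\partial_z$ there. Trivialize $\pi$ over this box, with fibre coordinate $\theta$. In $\operatorname{int}D^+$ choose a standard unknotted solid torus

$$A=\{(\vartheta,\rho):\ \vartheta\in S^1,\ \rho\in\mathbb R^{n-3},\ |\rho|\le3\}$$

such that $D\subset\{|\rho|<1\}$.

Put $I_1=[1,2]$, $I_2=[4,5]$ and $I_3=[7,8]$. Let $\tilde I_j$ be the closed $\frac12$-neighbourhood of $I_j$, and let $E_j=A\times\tilde I_j$. Choose a function $b(z)$ equal to $1,-1,0$ on $\tilde I_1,\tilde I_2,\tilde I_3$ respectively. Replacing the coordinate $\vartheta$ by $\vartheta+\int_7^zb$, we get

$$Y=\partial_z+b(z)\partial_\vartheta\qquad\text{on }A\times[0,9].$$

We call $(\theta,\vartheta,\rho,z)$ the *old chart*.

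**Lemma 5.1.** *There is an equivariant isotopy of the identity, supported over $\operatorname{int}S$, whose end $\Theta$ is the identity over $E_2\cup E_3$ and is given over $E_1$ by*

$$(\theta,\vartheta,\rho,z)\mapsto(\theta+\vartheta,\vartheta,\rho,z).$$

*Proof.* The set $E_1$ is a standard tube about an unknotted circle in a ball $K$, and $E_2\cup E_3$ lies in a ball $K'$ disjoint from $K$. The open set $O=\operatorname{int}S\setminus K'$ is connected. It contains $S^2\times B'$ for some small ball $B'$.

Embed $K$ in $O$ in two ways, as the product of $B'$ with a slightly enlarged northern or southern hemisphere. In both cases send the core of $E_1$ to the equator, with the same parametrization. Reflect one coordinate of $B'$ where necessary, so that both embeddings preserve orientation.

On $E_1$ the two embeddings then differ by a constant rotation of the normal disks through the angle $\pi$. After an isotopy near the core they agree on $E_1$.

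By the disk theorem, the two embeddings are the restrictions to $K$ of the ends of two compactly supported isotopies of $O$. Lift these to equivariant isotopies, with ends $\Theta_+$ and $\Theta_-$. The diffeomorphism $\Theta_-^{-1}\Theta_+$ covers the identity on $E_1$. There it rotates the fibres by a map $E_1\to S^1$. Up to homotopy, this map is the transition function of the Hopf bundle between the two hemispheres. So it is homotopic to $\pm\vartheta$.

Take the inverse if necessary, and compose with $\exp(fR)$ for a suitable function $f$ supported near $E_1$. ∎

*Proof of Theorem 3 in case (b).* Fix $C^k$ norms on the compact set $\{|w|\le4\}\subset T$. In the $i$-th slab we take $k=i$. The letter $C$ will denote constants which depend on $k$, on the old chart and on fixed cut-off functions, but not on any later choice.

*Step 1: an invariant flow close to $R$.* Let $N$ be a large integer, and put $v=3/N$. Transport $F$ and $Y$ by $\Theta^N$. This does not move $P$. The image of the old chart under $\Theta^N$ is the *new chart*, and in it we again have $Y=\partial_z+b\,\partial_\vartheta$.

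Over $E_2$ and $E_3$ the two charts agree. Over $E_1$ they have the same $\partial_z$, while

$$\partial_\vartheta^{\rm new}=\partial_\vartheta^{\rm old}+NR.$$

Let $\gamma(z)$ be 1 on $\tilde I_1$ and 0 on $\tilde I_2\cup\tilde I_3$. In the new chart define the lift

$$Y^h=\partial_z+b(z)\partial_\vartheta-N\gamma(z)R.$$

Over each $E_j$ it equals $\partial_z+b\,\partial_\vartheta$ in the old chart, which is independent of $N$.

Do this in every slab, and extend $Y^h$ to a lift of $Y$ over all of $Q$. Choose a function $\epsilon_0>0$ on $Q$ which, in each slab, is constant and less than $v$ on the domain of the new chart. Make it so small that all derivatives of $\epsilon_0Y^h$ tend to zero as $w\to0$.

In each slab take a fixed cut-off function $\kappa(\rho,z)$, supported in the interior of $E_1\cup E_2\cup E_3$, and equal to 1 on the three *zones* $\{|\rho|\le2,\ z\in I_j\}$. Put

$$L=R+\big(\epsilon_0+(v-\epsilon_0)\kappa\big)Y^h.$$

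Over $S$ we have $|L-R-\epsilon_0Y^h|_{C^k}\le Cv$.

In the new chart, $L$ is invariant under the torus of translations in $(\theta,\vartheta)$, and it preserves $\rho$. In the $j$-th zone it equals $v\partial_z+\omega_j$, where

$$\omega_1=-2R+v\partial_\vartheta,\qquad\omega_2=R-v\partial_\vartheta,\qquad\omega_3=R.$$

The essential point is that

$$\omega_1+\omega_2+\omega_3=0. \tag{3}$$

*Step 2: slowing down does not change the transit map.* Let $\sigma$ be any function as in Lemma 4.2. Let $\zeta(\rho)$ be a fixed cut-off function, supported in $\{|\rho|<2\}$ and equal to 1 for $|\rho|\le1$. Define $L_\sigma$ by replacing $v\partial_z$ in the $j$-th zone with

$$v\,\big(1-\zeta(\rho)(1-\sigma(z-\min I_j))\big)\,\partial_z.$$

Then $|L_\sigma-L|_{C^k}\le Cv$.

An orbit of $L_\sigma$ spends the same additional time $\tau(\rho)$ in each of the three zones. All transit maps between levels of $z$ are translations of the torus by amounts depending only on $\rho$, so they commute. By (3), $L_\sigma$ and $L$ have the same transit map from $z=0$ to $z=8$.

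*Step 3: replacing the modification.* The flow $L$ is parallel to a lift of $Y$. So $F$ is equivalent to a flow $G$ with $[G]=[X]$ which, near $Z$, equals $L$ except on compact subsets of the interiors of the sets $\pi^{-1}(P_i)$, and satisfies $dz(G)>0$ over the boxes.

Consider any slab close enough to $Z$. The transit map of $G$ across $P$ is that of $L$ followed by a diffeomorphism $\psi$ of $S^1\times D$. This $\psi$ is the end of an isotopy of the identity with compact support in the interior.

Choose $\sigma$ and $\Xi$ for $\psi$ and $v$ by Lemma 4.2. Regard $\Xi$ as a vector field over $P$, and put

$$G'=L_\sigma+\Xi.$$

Over $P$ we have $L_\sigma=R+v\sigma(z-7)\partial_z$. By Step 2 and Lemma 4.2, $G'$ and $G$ have the same transit map across the domain of the new chart.

The two flows agree near the boundary of this domain, and both have positive $z$-component in it. Following their orbits from the bottom, with $z$ as parameter, defines a diffeomorphism which is the identity near the boundary and takes the orbits of $G$ to those of $G'$. Convex combinations of $G$ and $G'$ also have positive $z$-component, so they are not tangent to $R$.

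Make this replacement in all slabs close to $Z$. The resulting flow $G'$ is equivalent to $F$, and $[G']=[X]$. Over the $i$-th slab,

$$|G'-R-\epsilon_0Y^h|_{C^i}\le C_iv_i.$$

The constant $C_i$ does not depend on $N_i$. So in Step 1 we can choose $N_i$ with $C_iv_i<1/i$. Outside the slabs, and near $Z$, we have $G'=R+\epsilon_0Y^h$. Hence all derivatives of $G'-R$ tend to zero as $w\to0$, and $G'$ extends smoothly by $R$. ∎

## 6 Cells, handles and the proofs of Theorems 1 and 2

Throughout this section $W$ is a manifold without boundary of dimension $n\ge4$.

**Definition 6.1.** A closed subset $Z\subset W$ is *fillable* if the following holds for every flow $X$ on $W$. For each flow $F$ on $W\setminus Z$ homotopic to the restriction of $X$, there is a flow on $W$ which is homotopic to $X$ and has as many non-periodic orbits as $F$.

We use two facts.

First, a properly embedded submanifold with trivial normal bundle, whose components have the form $S^1\times\mathbb R^k$ with $k\ge1$, is fillable. In positive codimension this is Theorem 3. In codimension zero its components are components of $W$, and we put the flow $\partial_\theta$ on them.

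Second, let $Z_1\subset Z$ be closed. If $Z\setminus Z_1$ is fillable in $W\setminus Z_1$, and $Z_1$ is fillable in $W$, then $Z$ is fillable in $W$.

**Lemma 6.2.** *There is a properly embedded surface in $\mathbb R^3$ whose components are diffeomorphic to $S^1\times\mathbb R$ and whose complementary components are diffeomorphic to $S^1\times\mathbb R^2$.*

*Proof.* For $j\in\mathbb Z$, let $r_j$ be the ray which rises vertically from $(0,0,j)$ to height $j+\frac12$ and then continues along a horizontal half-line. Let $H_j$ be the union of the half-space $\{x_3\le j\}$ and a thin closed tube about $r_j$, with all corners smoothed. The surfaces $\partial H_j$ are disjoint open annuli, and they form a locally finite family.

The complementary components are the sets $\operatorname{int}H_{j+1}\setminus H_j$. Pushing in the tube about $r_{j+1}$ identifies such a set with $\{j<x_3<j+1\}\setminus H_j$. This is the complement of an unknotted line in a copy of $\mathbb R^3$. ∎

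**Proposition 6.3.** *Every properly embedded $\mathbb R^k\subset W$, with $1\le k\le n$, is fillable.*

*Proof.* For $k\ge3$, multiply the decomposition of Lemma 6.2 by $\mathbb R^{k-3}$. The pieces are copies of $S^1\times\mathbb R^{k-1}$ and $S^1\times\mathbb R^{k-2}$. Their normal bundles are orientable, hence trivial. Now apply the two facts above.

For $k=1,2$, take a tubular neighbourhood $\mathbb R^k\times\mathbb R^{n-k}$. In it put $Z'=\mathbb R^k\times D^2$, where $D^2\subset\mathbb R^{n-k}$ is a flat closed disk. The subset $Z_1=\mathbb R^k\times\partial D^2$ is fillable. The rest of $Z'$ is a copy of $\mathbb R^{k+2}$, properly embedded in $W\setminus Z_1$, and it is fillable by the first case. So $Z'$ is fillable.

There is a diffeomorphism $W\setminus Z'\to W\setminus\mathbb R^k$ which is the identity outside a tube. Both manifolds deformation retract onto the complement of that tube, so this diffeomorphism respects the homotopy class of the restriction of $X$. Hence $\mathbb R^k$ is fillable. ∎

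**Proposition 6.4.** *Let $K$ be a compact manifold of dimension $n\ge4$. Let $K_0\subset\operatorname{int}K$ be a compact submanifold of the same dimension, possibly empty, such that every component of $K\setminus\operatorname{int}K_0$ meets $\partial K$. Let $X$ be a flow on $K$, and let $F_0$ be a flow on $\operatorname{int}K_0$ homotopic to the restriction of $X$. Then $\operatorname{int}K$ has a flow which is homotopic to $X$ and has as many non-periodic orbits as $F_0$.*

*Proof.* Up to a collar, $K$ is obtained from $K_0$ by attaching finitely many handles of index at most $n-1$. Suppose $K_{j+1}$ is $K_j$ with one of these handles attached. The open cocore is a properly embedded $\mathbb R^k\subset\operatorname{int}K_{j+1}$ with $k\ge1$. Its complement is diffeomorphic to $\operatorname{int}K_j$ by a map isotopic to the inclusion. Apply Proposition 6.3 to one handle after another. ∎

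*Proof of Theorem 1.* Let $X$ be a flow on $M$. Embed $S^1\times D^{n-1}$ in $M$. On it, $X$ is homotopic to $\partial_\theta$. Let $K_0$ be this solid torus with $m$ small disjoint open balls removed from its interior.

Identify $\operatorname{int}K_0$ with the open solid torus minus $m$ points lying on distinct circles, by a diffeomorphism isotopic to the inclusion. Then $\partial_\theta$ gives a flow $F_0$ on $\operatorname{int}K_0$. It is homotopic to $X$ and has exactly $m$ non-periodic orbits.

Choose a standard 3-sphere inside each of the $m$ balls, and one more in a ball disjoint from the solid torus. Let $Z$ be the union of these spheres, and let $K$ be the complement of a small open tubular neighbourhood of $Z$. Every component of $K\setminus\operatorname{int}K_0$ meets $\partial K$.

By Proposition 6.4, $M\setminus Z\cong\operatorname{int}K$ has a flow which is homotopic to $X$ and has exactly $m$ non-periodic orbits. Since $n\ge5$, Theorem 3 applies to $Z$ and gives the required flow on $M$.

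The last assertion follows because a closed connected manifold has a flow if its Euler characteristic vanishes, and has no line field otherwise. ∎

*Proof of Theorem 2.* Let $M$ be the connected sum in the statement. Then $\chi(M)=0$. It contains disjoint two-sided 3-spheres $Z,\Sigma_1,\dots,\Sigma_m$ whose union has connected complement.

To a closed collar of each $\Sigma_i$ attach a small orientable 1-handle on one side. The result is diffeomorphic to $S^1\times D^3$ minus an open ball. Let $K_0$ be the disjoint union of these $m$ pieces. As in the previous proof, $\operatorname{int}K_0$ has a flow $F_0$ which is homotopic to $\partial_\theta$ and has one non-periodic orbit in each piece.

Define $X$ to be $\partial_\theta$ on $K_0$, and the Hopf field on a closed collar of $Z$. The rest of $M$ is connected and $\chi(M)=0$. By the Poincaré–Hopf theorem and cancellation of zeros, $X$ extends to a flow on $M$.

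Let $K$ be the complement of a smaller open collar of $Z$. Proposition 6.4 gives a flow on $M\setminus Z$ which is homotopic to $X$ and has exactly $m$ non-periodic orbits. Theorem 3 then gives such a flow on $M$. ∎
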